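\documentclass[a4paper,reqno,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}

\newcommand{\vv}{\mathfrak{v}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\eps}{\varepsilon}

\title[The Aharoni--Berger conjecture for small multiplicities]{Rainbow matchings in equivalence relations and\\ the Aharoni--Berger conjecture for small multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Aharoni and Berger conjectured that any $n$ matchings of size $n+1$ in a bipartite multigraph have a rainbow matching of size $n$. Gao, Ramadurai, Wanless and Wormald conjectured that size $n+2$ suffices in every multigraph. We prove both conjectures, with no error term, when $n$ is large and the edge multiplicities are at most a small power of $n$. This includes all simple graphs. We also show that, for large $n$, any $n$ equivalence relations which share no nontrivial pair and have kernels of size at least $2n+3$ contain a rainbow matching. This solves a problem of Clemens, Ehrenm\"uller and Pokrovskiy up to an additive constant of $4$, and exactly for infinitely many $n$.
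\end{abstract}
\maketitle

\section{Introduction}

Let $A_1,\dots,A_n$ be equivalence relations on a finite set $X$. The \emph{kernel} $\ker(A_i)$ is the union of the classes of $A_i$ with at least two elements. A \emph{rainbow matching} consists of $2n$ distinct elements $x_1,y_1,\dots,x_n,y_n$ such that $x_i\sim_{A_i}y_i$ for all $i$. Grinblat's work on algebras of sets~\cite{Gr} leads to the question of the least kernel size $\vv(n)$ that forces a rainbow matching. Clemens, Ehrenm\"uller and Pokrovskiy~\cite{CEP} proved that $\vv(n)=3n+o(n)$, and Munh\'a Correia and Sudakov~\cite{MS} showed that $\vv(n)=3n-2$ for large $n$. In the extremal example all the relations coincide, and the opposite situation was proposed for study in~\cite{CEP}.

\begin{problem}[Clemens, Ehrenm\"uller and Pokrovskiy~\cite{CEP}]\label{prob}
What is the least kernel size $\vv^*(n)$ that forces a rainbow matching if no two distinct elements are equivalent under more than one of the relations?
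\end{problem}

It is known that $\vv^*(n)\ge 2n-1$, see~\cite{CEP}. Munh\'a Correia and Yepremyan~\cite{MY} proved that $\vv^*(n)=2n+o(n)$. They expected a non-asymptotic bound to be hard, because of the connection with transversals in Latin squares. We prove such a bound.

\begin{theorem}\label{thm:rel}
For all sufficiently large $n$ we have $\vv^*(n)\le 2n+3$, with equality if $n+1$ is a power of $2$.
\end{theorem}

Joining $x$ and $y$ in colour $i$ whenever $x\sim_{A_i}y$ turns Problem~\ref{prob} into a question about edge-coloured graphs, in which a matching is \emph{rainbow} if its colours are distinct. The two central conjectures of this kind concern colour classes that are matchings.

\begin{conjecture}[Aharoni and Berger~\cite{AB}]\label{conj:AB}
Any $n$ matchings of size $n+1$ in a bipartite multigraph have a rainbow matching of size $n$.
\end{conjecture}

\begin{conjecture}[Gao, Ramadurai, Wanless and Wormald~\cite{GRWW}]\label{conj:GRWW}
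Any $n$ matchings of size $n+2$ in a multigraph have a rainbow matching of size $n$.
\end{conjecture}

Pokrovskiy proved Conjecture~\ref{conj:AB} with $n+o(n)$ in place of $n+1$, first for simple graphs~\cite{P1} and then in general~\cite{P2}. Asymptotic forms of Conjecture~\ref{conj:GRWW} under a bound on the edge multiplicities are due to Gao, Ramadurai, Wanless and Wormald~\cite{GRWW} and to Keevash and Yepremyan~\cite{KY}. Munh\'a Correia, Pokrovskiy and Sudakov~\cite{MPS} obtained the error terms $O(n^{3/4})$ and $O(n^{15/16})$, respectively, for arbitrary multiplicities. Conjecture~\ref{conj:AB} generalises the Ryser--Brualdi--Stein conjecture that every Latin square of order $n+1$ has a partial transversal of size $n$. That conjecture was proved for large $n$ by Montgomery~\cite{Mo}, whose argument applies to suitably pseudorandom properly coloured bipartite graphs; see also~\cite{BMMP}.

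Our main result gives the conjectured bounds exactly, assuming only that $n$ is large and the multiplicities are small.

\begin{theorem}\label{thm:main}
There is $n_0$ such that the following holds for all integers $n\ge n_0$ and $1\le\mu\le n^{1/10000}$. Let $G$ be a multigraph whose edges are coloured with $n$ colours, with at most $\mu$ edges between any two vertices. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $G$ is bipartite and each colour class is a matching of size at least $n+1$.
\item[(b)] Each colour class is a matching of size at least $n+2$.
\item[(c)] Each colour class covers at least $2n+2\mu+1$ vertices and is a vertex-disjoint union of single edges and cycles of length at least $3$.
\end{enumerate}
Then $G$ contains a rainbow matching of size $n$.
\end{theorem}

Every nontrivial clique is spanned by an edge or a cycle, so (c) with $\mu=1$ gives the upper bound in Theorem~\ref{thm:rel}. In our range of $\mu$, it also replaces the term $O(n/(\log n)^{1/4})$ by $1$ in the bound $2n+2\mu+O(n/(\log n)^{1/4})$ of~\cite{MPS} for Grinblat's problem with multiplicity $\mu$. Furthermore, Alspach~\cite{Al} conjectured that every $2$-factorisation of a simple $2n$-regular graph has a rainbow matching of size $n$. For large $n$ this was known for graphs with at least $2n+n^{3/4+o(1)}$ vertices~\cite{MPS}, and (c) proves it for all orders other than $2n+1$ and $2n+2$. We do not use the results of~\cite{Mo}, so (a) also gives a new and short proof that large Latin squares have a partial transversal missing only one symbol.

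Known examples show that the bounds are sharp. For (a), take the cyclic Latin square of even order $n$. For (b) and Theorem~\ref{thm:rel}, let $n=2^k-1\ge3$, take two disjoint copies of the complete graph on $\mathbb F_2^k$, and give $xy$ the colour $x+y$, as in~\cite{MM}. Each colour is a matching on $2n+2$ vertices. A rainbow matching of size $n$ would miss two vertices, which lie in the same copy by parity. The colours sum to zero and so do the vertices. Hence these two vertices would be equal, which is absurd.

We prove Theorem~\ref{thm:main} in the next section, apart from a probabilistic lemma whose proof is in the appendix.

\section{Proof of Theorem~\ref{thm:main}}

We start from a random rainbow matching that misses few colours (Lemma~\ref{lem:random}). Short augmenting paths then bring it to the required size, at the price of using some uncoloured pairs of vertices (Lemma~\ref{lem:augment}). Finally, these pairs are traded one by one for the missing colours (Lemma~\ref{lem:absorb}). In the difficult case, a trade moves two or three uncovered vertices along alternating paths of length $O(\log n)$. A random matching is unlikely to contain such paths with any one pattern of colours. The main new point is to allow exponentially many patterns, which makes it unnecessary to analyse any algebraic structure of the colouring.

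Moving uncovered vertices in this way goes back to Hall~\cite{Ha}, and spare vertices also appear in the addition structure of~\cite{Mo}. Improving a random rainbow matching by alternating paths is the strategy of Keevash, Pokrovskiy, Sudakov and Yepremyan~\cite{KPSY}.

We first fix some notation. Throughout, $n$ is large, implicit constants are absolute, and
\[
\tau=n^{-1/10000},\quad \eps=\tau^3,\quad \gamma=\tau^7,\quad \lambda=\gamma^3,\quad \eta=\tau^{25},\quad \delta=\eta^2,\quad K=8/\lambda .
\]
Thus $\mu\le1/\tau$. Let $N$ be $2n+2$, $2n+4$ or $2n+2\mu+1$ in case (a), (b) or (c), respectively. Let $V=V(G)$, and let $V_c$ be the set of vertices covered by colour $c$. By deleting single edges, and replacing cycles by maximum matchings in them, we may assume that $|V_c|\in\{N,N+1\}$ for all $c$.

We may also assume that $|V|\le100n^{3/2}$. Otherwise, let $V'$ be the larger vertex class in case (a), and $V'=V$ in the other cases. Some $x\in V'$ is covered by at most $\sqrt n/10$ colours. At most $2n^{3/2}$ vertices share a colour with $x$ or are within distance two of $x$, and we identify $x$ with any other vertex of $V'$. This preserves the hypotheses, and a rainbow matching in the new graph gives one in $G$.

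Orient the monochromatic cycles. For $x\in V_c$, let $\phi_c(x)$ be the successor of $x$ on its cycle of colour $c$, or the other end of its single edge of colour $c$. Then $\phi_c$ is a permutation of $V_c$, and for given $x,y$ at most $\mu$ colours satisfy $\phi_c(x)=y$. Put $\omega(e)=1/2$ for edges of monochromatic cycles and $\omega(e)=1$ for all other edges. Finally, let
\[
\rho(x)=\tfrac1n\big|\{c:x\in V_c\}\big|,\qquad L=\{x:\rho(x)\le1/2\},\qquad U=V\setminus L.
\]
Since $\sum_x\rho(x)\le N+1$, we have $|U|\le5n$.

We need to control both the edges of a matching and the vertices that it leaves uncovered.

\begin{definition}
A \emph{point} is a vertex or a colour. An edge $e=xy$ of colour $c$ is identified with the \emph{edge item} $\{x,y,c\}$, of \emph{mass} $m(e)=2\omega(e)/|V_c|$. A vertex $x$ with $\rho(x)<1$ gives the \emph{vertex item} $\{x\}$, of mass $1-\rho(x)$. A \emph{packing} $S$ is a set of pairwise disjoint items, and $V(S)$ is the set of vertices in them. The \emph{overlap} of a random packing $S$ is
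\[
\ov(S)=\EE\Big[\mathbf 1_{S\cap S'\ne\emptyset}\prod_{e\in S\cap S'}\frac{15}{m(e)}\Big],
\]
where $S'$ is an independent copy of $S$.
\end{definition}

Edge items have mass between $1/(3n)$ and $1/n$. The items containing a given point have total mass at most $1$, with equality for colours. Those containing two given points have total mass at most $\mu/n$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:random}
Let $S_1,S_2,\dots$ be at most $n^{10}$ random nonempty packings, each with at most $\log^2n$ items. Suppose that $\ov(S_i)\le1/t_i$, where $t_i\ge n^{0.95}$. Then there is a packing that covers all but at most $n^{7/8}$ colours and contains, for each $i$, at least $t_i/4$ pairwise disjoint outcomes of $S_i$.
\end{lemma}

Next we describe the pairs that may temporarily be used without a colour.

\begin{definition}
A vertex $x$ is \emph{$\alpha$-open} if there are at least $\alpha n$ edges of distinct colours inside $L\cup\{x\}$ such that no vertex other than $x$ lies on two of them. Let
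\[
W(x,y)=\{(u,v)\in U^2: xu,\ uv,\ vy\text{ are edges of }G\}.
\]
A pair $xy$ of distinct vertices, adjacent or not, is \emph{$\alpha$-flexible} if it contains an $\alpha$-open vertex or $|W(x,y)|\ge\alpha n^2$. An edge of $G$ is \emph{rare} if it is not $\gamma$-flexible.
\end{definition}

\begin{lemma}\label{lem:rare}
Every vertex lies on at most $\eps n$ rare edges, and there are at most $6\eps n^2$ rare edges.
\end{lemma}

\begin{proof}
A greedy choice shows that a vertex which is not $\gamma$-open sends at most $3\mu\gamma n$ edges to $L$. Suppose that $x$ lies on more than $\eps n$ rare edges. Then rare edges join $x$ to a set $Y\subseteq U$ of at least $\eps n/(2\mu)$ vertices. No vertex of $Y$ is $\gamma$-open, so each has at least $n/(3\mu)$ neighbours in $U$. By the Cauchy--Schwarz inequality, there are at least $(|Y|n/3\mu)^2/(5n)$ triples $(u,v,y)\in Y\times U\times Y$ with $v$ adjacent to $u$ and $y$. So some $y\in Y$ has $|W(x,y)|\ge\eps n^2/(90\mu^3)\ge\gamma n^2$, a contradiction.

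It follows that at most $5\eps n^2$ rare edges meet $U$. If $L$ spans more than $7\gamma n^2$ edges, then we greedily find a rainbow matching of size at least $\gamma n$ in it. In that case every vertex is $\gamma$-open and no edge is rare.
\end{proof}

Let $M$ be a matching in the complete graph on $V$, and let $F$ be a set of colours. We call an $M$-alternating path \emph{cheap} if it has at most $\tau^{-8}$ pairs outside $M$, and those of them that are not $\lambda$-flexible are edges of $G$ with distinct colours from $F$.

\begin{lemma}\label{lem:augment}
Suppose that $|M|\le n+1$, $2|M|<N$ and $|F|\ge n/150$. Then one of the following holds.
\begin{enumerate}
\item[(i)] There is a cheap augmenting path.
\item[(ii)] We are in case \textup{(c)} and $N\le2|M|+2\mu$. Moreover, there is a set $B$ spanning at least $n^2/(5\mu)$ edges of $G$ such that each vertex of $B$ is reached from an uncovered vertex by a cheap alternating path of even length.
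\end{enumerate}
\end{lemma}

\begin{proof}
We use the Gallai--Edmonds theorem, see~\cite{LP}. For a graph $H$, let $D$ be the set of vertices missed by some maximum matching, let $A$ be the set of their neighbours outside $D$, and let $C$ be the set of remaining vertices. By a \emph{component} we mean a component of $H[D]$. The theorem states that the components are factor-critical, and that a maximum matching is perfect on $C$, is near-perfect on each component, and matches $A$ into distinct components. Thus, if $M$ is a maximum matching of $H$,
\begin{equation}\label{eq:GE}
|M|=|A|+\frac{|C|}2+\sum_B\frac{|B|-1}2,
\end{equation}
where $B$ runs over the components. In this situation put
\[
\Phi(H)=n\,|D\cap V(M)|+\sum_B|B|(|B|-1)\le20n^2.
\]
Adding an edge without increasing the matching number can only enlarge $D$, so neither term of $\Phi$ decreases.

Let $b=n/(10^4\mu)$. Start with the graph $H$ on $V$ formed by $M$ and all $\gamma$-flexible pairs. As long as possible, add an edge of $G$ which has a colour from $F$ not added before, and which increases either the matching number, or $\Phi$ by at least $b^2$. Stop as soon as the matching number increases. Only $O(\mu^2)$ edges are added.

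\begin{claim}\label{cl:short}
Every $M$-alternating path in $H$ can be replaced by a cheap one with the same ends and the same parity of length.
\end{claim}

\begin{proof}
Orient the path, and list its $\gamma$-flexible pairs outside $M$ as $x_1y_1,x_2y_2,\dots$. For $i\le j$, we may replace the segment from $x_i$ to $y_j$ by the pair $x_iy_j$. Do this for the first and last pairs whose first vertex is $\gamma$-open, and then for the first and last pairs whose second vertex is $\gamma$-open. Now at most two listed pairs contain a $\gamma$-open vertex. For the others, $W_i=W(x_i,y_i)$ has size at least $\gamma n^2$.

Take the first of these, say with index $i$, and the last $j$ with $|W_i\cap W_j|\ge\lambda n^2$. Since $W_i\cap W_j\subseteq W(x_i,y_j)$, the shortcut $x_iy_j$ is $\lambda$-flexible. Use it and continue after $y_j$. The sets $W_i$ at which shortcuts start have pairwise intersections smaller than $\gamma^3n^2$. Any $\lceil26/\gamma\rceil$ of them would have a union larger than $25n^2\ge|U|^2$. So at most $O(\mu^2)+2+27/\gamma\le\tau^{-8}$ pairs outside $M$ remain.
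\end{proof}

If the matching number has increased, Claim~\ref{cl:short} gives (i). Assume therefore that $M$ is a maximum matching of the final graph $H$. Call an edge of $G$ \emph{crossing} if it joins a component to another component or to $C$. Crossing edges are not in $H$, so they are rare. Call a component \emph{large} if it has at least $b$ vertices, and \emph{small} otherwise. Let $t$ be the number of large components.

\begin{claim}\label{cl:large}
We have $t\le2\mu$, and each large component spans at least $n^2/(5\mu)$ edges of $G$.
\end{claim}

\begin{proof}
Let $\omega(B)$ be the weight of the edges of $G$ inside $B$, and put $f(B)=(|B|-1)/2-\omega(B)/n$. The weight at a vertex is at most $n$, so Lemma~\ref{lem:rare} gives
\[
N/2\le|A|+|C|/2+\sum_B\omega(B)/n+6\eps n.
\]
With \eqref{eq:GE}, this yields $\sum_Bf(B)\le6\eps n$. On the other hand,
\[
f(B)\ge\max\Big\{-\frac12,\ \frac{|B|-1}2\Big(1-\frac{\mu|B|}n\Big)\Big\}.
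\]
Thus only $O(\mu)$ terms are negative, and $f(B)\le7\eps n$ for every $B$. For large $B$, this implies $|B|\ge(1-O(\eps\mu))n/\mu$ and $\omega(B)\ge n^2/(5\mu)$. Since $\sum_B(|B|-1)\le2n+2$ and $\eps\mu^2=o(1)$, we get $t\le2\mu+o(1)$.
\end{proof}

At least $n/200$ colours of $F$ have not been added. Restrict $\omega$ to these colours, divide by their number, and call the result $P$. From now on, we consider only edges of $G$ with these colours, and weights refer to $P$. The total weight is at least $N/2$. The weight at a vertex is at most $1$, that on a pair is at most $0.02/b$, and that of the rare edges at a vertex is at most $\beta=200\eps$. Adding a crossing edge to $H$ preserves the matching number and increases $\Phi$ by less than $b^2$.

Let $Y$ be the set of vertices of $C$ on crossing edges. Let $xy$ be crossing with $y\in Y$, and let $y'$ be the $M$-partner of $y$. Some maximum matching of $H$ misses $x$ and agrees with $M$ on $C$. Switching along an alternating path shows that adding $xy$ moves into $D$ the $M$-partner of every $H$-neighbour of $y'$ in $C$. So $y'$ has fewer than $b$ such neighbours, and it sends weight at most $0.02+\beta$ into $C$. Therefore
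\begin{equation}\label{eq:C}
\text{the weight inside $C$ is at most }|C|/2-0.45|Y|.
\end{equation}

Now let $e$ be a crossing edge between two components, and let $B_e$ be the component for $H+e$ that contains it. By the bound on the increase of $\Phi$, the set $B_e$ contains at most one large component of $H[D]$, and fewer than $2b$ vertices of small ones. Every component adjacent in $H$ to a vertex of $A\cap B_e$ lies in $B_e$. Let $T$ be the union of the sets $A\cap B_e$ over all such $e$. It follows that each vertex of $T$ sends weight at most $0.04+\beta$ to small components.

Since $M$ is near-perfect on $B_e$, all but at most one of the components inside $B_e$ are matched by $M$ to $T$. So each vertex of $T$ is adjacent in $H$ to at most one component not matched to $T$, and at most $2|T|$ components are adjacent to $T$. These include both components met by $e$, because the factor-critical graph on $B_e$ has no bridge. Hence the crossing edges that do not meet a small component of order at least $3$ have total weight at most $\beta|Y|+2\beta|T|$. Indeed, each of them meets $Y$ or a one-vertex component adjacent to $T$. For a small component $B$ with $|B|\ge3$, the edges inside $B$ and the crossing edges at $B$ together have weight at most $(0.01+\beta)|B|\le(|B|-1)/2$.

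We bound the total weight in two ways. The weight inside a large component $B$ is at most $|B|/2$, and at most $(|B|-1)/2$ if the colours are matchings. Put $t'=0$ in cases (a) and (b), and $t'=t$ in case (c). Counting $|A|$ for the edges meeting $A$, and using \eqref{eq:GE} and \eqref{eq:C}, we obtain
\begin{equation}\label{eq:one}
N/2\le|M|+t'/2-0.4|Y|+2\beta|T|.
\end{equation}
Alternatively, let $X$ be the union of $T$, $C$ and the large components. Count $|A|-|T|$ for the edges meeting $A\setminus T$, count $|X|/2$ for those inside $X$, and count $(0.04+\beta)|T|$ for those between $T$ and small components. This gives
\begin{equation}\label{eq:two}
N/2\le|M|+t/2-0.4|T|+\beta|Y|.
\end{equation}
As $N>2|M|$, adding \eqref{eq:one} and \eqref{eq:two} shows that $|T|\le3t$. So $\beta|T|=o(1)$, and \eqref{eq:one} yields $N\le2|M|+t'$ by integrality. In particular $t'\ge1$, and (ii) follows from Claims~\ref{cl:short} and~\ref{cl:large}.
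\end{proof}

We turn to the trading of flexible pairs for colours. A vertex $x$ is \emph{saturated} if $\rho(x)>1-\delta$. A colour is \emph{loose} if it covers at least $\delta n$ unsaturated vertices. We call $G$ \emph{loose} if all its colours are loose, and \emph{tight} otherwise.

Suppose that $G$ is tight. Then at least $(2-\delta)n$ vertices are saturated. Hence there are $2n+O(\delta n)$ saturated vertices, and the sum of $\rho$ over the others is $O(\delta n)$. Let $V_0$ be the set of saturated vertices that send at most $\eta n$ edges to unsaturated ones. By Markov's inequality, it contains all but $O(\eta n)$ saturated vertices. Call a colour \emph{good} if it covers at most $\eta n$ unsaturated vertices. For good $c$ we have $|V_c\triangle V_0|=O(\eta n)$. The following properties are now immediate.
\begin{enumerate}
\item[(T1)] All but $O(\eta n^2)$ edges lie inside $V_0$. All but $O(\eta n)$ colours are good, and the others are loose.
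\item[(T2)] If $x\in V_0$, then $\phi_c(x)$ is defined and lies in $V_0$ for all but $O(\eta\mu n)$ colours $c$.
\item[(T3)] If $c$ is good, then $\phi_c(x)$ is defined and lies in $V_0$ for all but $O(\eta n)$ vertices $x\in V_0$.
\end{enumerate}
A \emph{spare set} is a set of three vertices of $V_0$ in cases (b) and (c), and a set of two vertices of $V_0$ in different vertex classes in case (a).

If $G$ is loose, we declare all colours good, and the only spare set is the empty set.

\begin{definition}
Let $d$ be a colour, $xy$ a pair, and $Z$ a spare set avoiding $x$ and $y$. A packing $S$ is an \emph{absorber} for $(d,xy,Z)$ if, provided that its items avoid $\{d,x,y\}\cup Z$, the following holds. There is a rainbow matching inside $V(S)\cup\{x,y\}\cup Z$ whose colours are exactly $d$ and the colours of $S$, and which leaves some spare set $Z'\subseteq V(S)$ uncovered.

A packing $S$ is an \emph{exchanger} for $d$ if it has exactly one edge item, this item has a good colour, and $V(S)$ spans an edge of colour $d$.
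\end{definition}

\begin{lemma}\label{lem:absorb}
For every good colour $d$, every $\lambda$-flexible pair $xy$ and every spare set $Z$ avoiding $x$ and $y$, there is a random absorber for $(d,xy,Z)$. For every colour $d$ that is not good, there is a random exchanger for $d$. Each of these random packings is nonempty, has $O(\log n)$ items and overlap at most $n^{-0.95}$, and has only unsaturated vertices as vertex items.
\end{lemma}

\begin{proof}
Each construction below succeeds with probability $1-o(1)$. We condition on success, which changes our estimates by a factor $1+o(1)$.

Every absorber begins with a random \emph{link}. If one of $x,y$ is $\lambda$-open, choose uniformly an edge of good colour from a family witnessing this, and call its colour $c_1$. The link consists of the vertex items of the ends of this edge other than the open vertex. We call such a link \emph{short}.

Otherwise, fix for each $(u,v)\in W(x,y)$ three edges $xu,uv,vy$, and call their colours $c_1,c_2,c_3$. Any two of these colours determine $(u,v)$ up to four choices. So by (T1), all three are good for at least half of the pairs. Choose such a pair uniformly. The link consists of the edge item $uv$, and we call it \emph{long}.

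Once $x$ and $y$ are available, a short link lets us place the colour $c_1$. A long link lets us place $c_1$ and $c_3$ in return for an edge of colour $c_2$. Moreover:
\begin{enumerate}
\item[(L)] Each $c_i$ takes a given value with probability at most $K/n$, and any two take given values with probability at most $K/n^2$. The link contains a given vertex item with probability at most $K/n$, and a given edge item with probability at most $K/n^2$.
\end{enumerate}

\medskip\noindent\emph{Loose colours.}
For a loose colour $d$ and most colours $c$, we define a random \emph{$(d,c)$-gadget}. It has one edge item, of colour $c$, and its vertices span an edge of colour $d$. Fix a set $X\subseteq V_d$ of at least $\delta n/2$ unsaturated vertices such that the vertices of $\phi_d(X)$ are either all unsaturated or all saturated.

In the first case, every $c$ is \emph{suitable} for $d$. The gadget consists of $\{v\}$, $\{\phi_d(v)\}$ and the edge $u\phi_c(u)$ of colour $c$, for independent uniform $v\in X$ and $u\in V_c$.

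In the second case, $c$ is \emph{suitable} if $\phi_c(\phi_d(v))$ is defined and differs from $v$ for at least half of the vertices $v\in X$. Choose such a $v$ uniformly and put $u=\phi_d(v)$. The gadget consists of $\{v\}$ and the edge $u\phi_c(u)$ of colour $c$. For each $v$ at most $\delta n+\mu$ colours fail, so all but $3\delta n$ colours are suitable.

In both cases, a given vertex lies in the gadget with probability $O(1/\delta n)$. For a colour $d$ that is not good, a $(d,c)$-gadget with a uniform good suitable $c$ is an exchanger, of overlap $O(\delta^{-3}/n)$.

Suppose that $G$ is loose. Let $S$ consist of the link, a $(d,c_1)$-gadget and, if the link is long, a $(c_2,c_3)$-gadget. The gadgets are chosen independently given the link. By (L) and $\delta K=o(1)$, with probability $1-o(1)$ the colours are suitable and all items are disjoint. Then $S$ is an absorber.

Fix an outcome $S'$, and consider the event that $S\cap S'$ is nonempty and has exactly $j$ edge items. For $j=0$ its probability is $O(K/n+1/\delta n)$. For $j\ge1$, distinguishing whether one of these items is the link, its probability is
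\[
O\big(Kn^{-2}(\delta n)^{1-j}+Kn^{-j}(\delta n)^{-j}\big),
\]
where the second term occurs only for $j\le2$. In all cases this is $O(K\delta^{-2}n^{-j-1})$. There are at most four vertex items, each of mass at least $\delta$. So $\ov(S)=O(K\delta^{-6}/n)\le n^{-0.95}$.

\medskip\noindent\emph{Absorbers when $G$ is tight.}
From now on, regard each $\phi_c$ as a partial injection from $V_0$ to $V_0$. Write $Z=\{z_0\}\cup\{z_j:j\in J\}$, where $J=\{1\}$ or $J=\{1,2\}$. Let $Q=10^4$, $k=\lceil\log_2n\rceil$ and $s=3kQ$.

Choose uniform colours $o_{r,i}$ for $0\le r<3k$ and $i\in[Q]$, uniform colours $h_j$ for $j\in J$, and uniform permutations $\sigma_1,\dots,\sigma_{3k}$ of $[Q]$ that fix each of $1,2,3$. All these choices are independent of each other and of the link. Put
\[
o_{3k,i}=o_{0,i},\qquad p_{r,i}=o_{r-1,\sigma_r(i)},\qquad g_j=o_{3k,j}\quad(j\in J).
\]
Then overwrite the following entries:
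\[
p_{1,j}:=h_j\ \ (j\in J),\qquad o_{k,1}:=c_1,\quad p_{k+1,1}:=d,
\]
and, if the link is long, also $o_{2k,1}:=c_3$ and $p_{2k+1,1}:=c_2$. Consider the word obtained by concatenating the \emph{blocks}
\[
p_{r,1}\,o_{r,1}\,p_{r,2}\,o_{r,2}\cdots p_{r,Q}\,o_{r,Q}\qquad(r=1,\dots,3k).
\]
We regard its letters as random variables, and call those other than $c_1,c_2,c_3,d$ \emph{free}. Each of $g_j,h_j$ occurs once in the word, and every other free variable occurs twice.

Starting at $w_0=z_0$, apply $\phi_c$ for the successive letters $c$ to obtain the \emph{main walk} $w_0,w_1,\dots,w_{2s}$. For $j\in J$, let $z_j'=\phi_{g_j}(z_j)$ and $z_j''=\phi_{h_j}(z_j')$. Let $S$ consist of the link, the $s$ edges of the main walk that belong to the letters $o_{r,i}$, and the \emph{side edges} $z_j'z_j''$ of colour $h_j$.

If all these items are defined and pairwise disjoint, then $S$ is an absorber. Indeed, take the edges of the main walk that belong to the letters $p_{r,i}$, the edges $z_jz_j'$ of colour $g_j$, and the one or two edges that the link lets us place. They use $d$ and each colour of $S$ exactly once, and they leave the spare set $\{w_{2s}\}\cup\{z_j'':j\in J\}$ uncovered.

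We shall repeatedly use the following consequence of injectivity and the multiplicity bound.
\begin{enumerate}
\item[($*$)] Suppose that a free variable occurs exactly once in a composition of maps $\phi_c^{\pm1}$. Conditionally on all other choices, the composition sends a given vertex to a given vertex with probability at most $\mu/n$.
\end{enumerate}
In particular, conditionally on everything but $h_1$, each $w_i$ with $i\ge1$ takes any given value with probability at most $\mu/n$.

\begin{claim}\label{cl:valid}
With probability $1-o(1)$, the items of $S$ are defined and pairwise disjoint, and for each $i\ge1$ at most $10$ colours $c$ of $S$ satisfy $\phi_c(w_i)\in\{w_1,\dots,w_{2s}\}$.
\end{claim}

\begin{proof}
By (T2), the vertices $w_1,z_j',z_j''$ are defined with probability $1-O(\eta\mu)$. By (T1), (T3) and the remark after ($*$), each further step of the main walk fails with probability $O(\eta\mu)$, and $s\eta\mu=o(1)$. By (L), the colours of $S$ are distinct with probability $1-O(s^2K/n)$.

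Fix the permutations. We show that a subword which does not contain $g_1$ has at least one free variable occurring exactly once in it if its length is $2$, and at least two if it is longer. As the permutations fix $1,2,3$, two occurrences of a variable are at distance at least $7$. This settles subwords of length at most $7$, since they contain at most one letter that is not free. For a longer subword, let $r$ be the last block it meets. If it has at least six letters in this block, then three of them are of the form $o_{r,i}$. They occur only once in the subword, and at least two are free. Otherwise, it contains $o_{r-1,Q-1}$ and $o_{r-1,Q}$ exactly once.

Let $1\le i<i'$. Clearly $w_i\ne w_{i+1}$. If $i'\ge i+2$, then the subword between $w_i$ and $w_{i'}$ has a free variable occurring exactly once, possibly $g_1$. By ($*$), the corresponding map has $O(\mu)$ fixed points in $V_0$ in expectation. This map does not depend on $h_1$, so $\PP(w_i=w_{i'})=O(\mu^2/n)$.

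Similarly, let $c$ be a free variable other than $g_1$, $h_1$ and the two letters on either side of $w_i$. For any $i'\ge1$ with $i'\ne i$, the equation $\phi_c(w_i)=w_{i'}$ says that $w_i$ is fixed by a composition in which $h_1$ does not occur and some free variable occurs exactly once. This variable is $c$ if $|i-i'|\le2$, and comes from the subword otherwise. So the equation holds with probability $O(\mu^2/n)$. At most nine colours of $S$ have been excluded here, and a union bound gives the last assertion.

It remains to consider the vertices of the link and the side edges. Applying ($*$) to $g_j$ shows that side edge $j$ avoids the link and any other side edge with probability $1-o(1)$. Among these vertices only $z_1''$ depends on $h_1$, so with probability $1-o(1)$ the others avoid $w_1,\dots,w_{2s}$. Finally, consider the equation $w_i=z_1''$. Apply ($*$) to $g_1$ if $w_i$ precedes that letter, to $o_{0,Q}$ if $w_i$ follows it and $i<2s$, and to $h_2$ if $i=2s$ and $2\in J$. If $i=2s$ and $J=\{1\}$, then the two vertices lie in different vertex classes.
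\end{proof}

We call an outcome \emph{valid} if it is as in Claim~\ref{cl:valid}. The next claim completes the proof of the lemma.

\begin{claim}
Conditioned on being valid, $S$ has overlap at most $K\mu^2(\log n)^{O(1)}/n$.
\end{claim}

\begin{proof}
Fix a valid outcome $S'$. It has at most $2s$ colours and $3s$ vertices. Put $\theta=3s\mu/n$. The \emph{positions} of $S$ are the items of the link, the side edges, and the \emph{steps} $(r,i)$, where step $(r,i)$ carries the edge belonging to $o_{r,i}$. A step is \emph{ordinary} if $r<3k$ and $o_{r,i}$ is free. The other $O(1)$ positions are \emph{special}.

For a set $I$ of positions, let $E_I$ be the event that $S$ is valid and its items in these positions belong to $S'$. Let $a(I)=(45n)^{e(I)}\PP(E_I)$, where $e(I)$ is the number of positions in $I$ that carry edge items. As vertex items of the link have mass at least $1/2$, it suffices to bound $\sum_{I\ne\emptyset}a(I)$.

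Let $I_0$ be the set of ordinary steps in $I$. Call every step other than $(3k,3),\dots,(3k,Q)$ an \emph{anchor}. A \emph{gap} is an ordinary step outside $I$ which is the last ordinary step before some anchor in $I$. Let $f$ be the number of gaps. Then $I_0$ consists of at most $f+1$ intervals in the sequence of ordinary steps. Put $\chi=1$ if the link is long and $I$ contains all three positions with colours $c_1,c_2,c_3$, and $\chi=0$ otherwise.

Expose first the link, the $o_{0,i}$ and the $h_j$. Then, for $r=1,2,\dots$, expose $\sigma_r$ followed by the colours of the ordinary steps of block $r$ in order. The event $E_I$ imposes the following conditions.
\begin{enumerate}
\item[(1)] The colours of the $e'=e(I)-|I_0|$ edge items in special positions of $I$ occur in $S'$. By (L), this has probability at most $K(2s)^{e'}n^{\chi-e'}$.
\item[(2)] At each step in $I_0$, the new colour is that of the unique edge of $S'$ at the current vertex. This has conditional probability at most $1/n$.
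\item[(3)] At each gap, the new colour must lead the walk to a vertex of $S'$ at the start of the edge of the anchor. The letters in between are already known, since the permutations fix $1$ and $2$. By ($*$), this has conditional probability at most $\theta$.
\end{enumerate}

Along long intervals of $I_0$ we can improve on (2). At most three edges of $S'$ are not on its main walk. Fix the steps of $S$ that carry them, at the cost of a factor $O(s^3)$. Call block $r$ \emph{locked} if all steps of blocks $r-1$ and $r$ lie in $I_0$ and none of them is one of these steps. In a locked block, the letters $p_{r,i}$ are distinct colours of $S'$, and each of them leads from one vertex of the main walk of $S'$ to another. As $S'$ is valid, there are at most $10$ possibilities for each successive $p_{r,i}$, and then $o_{r,i}$ is determined. Thus at most $10^Q$ of the $(Q-3)!\,n^Q$ choices for the block are compatible with $E_I$. Since $10^Q/(Q-3)!\le90^{-Q}$, each locked block improves (2) by a factor $90^{-Q}$.

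An interval of $\ell$ steps of $I_0$ contains at least $\ell/Q-O(1)$ locked blocks. So for an absolute constant $C_0$,
\begin{equation}\label{eq:a}
a(I)\le K(\log n)^{O(1)}\,C_0^{\,f}\,n^\chi\,\theta^{f}\,2^{-|I_0|}.
\end{equation}
We next show that every nonempty $I$ satisfies
\begin{equation}\label{eq:b}
a(I)\le K(\log n)^{O(1)}\,C_0^{\,f}\,n^\chi\,\theta^{\max\{f,\,1+\chi\}}.
\end{equation}
Suppose that $I$ contains a special anchor. The $2k$ ordinary steps preceding it either include a gap, or all lie in $I$, in which case $2^{-|I_0|}\le n^{-2}\le\theta^2$. These sets of steps are disjoint for the anchors $(k,1)$ and $(2k,1)$, which both lie in $I$ if $\chi=1$. So \eqref{eq:b} follows from \eqref{eq:a}.

We may therefore assume that $I$ contains no special anchor, so that $\chi=0$, and that $f=0$. We need one more factor $\theta$. If $I$ contains side edge $j$, it comes from the condition $z_j'\in V(S')$, since $g_j$ was not restricted in (1). Assume that $I$ contains no side edge, so that $h_1$ was not restricted in (1). If $I_0\neq\emptyset$, then $(1,1)\in I$ because $f=0$, and the factor comes from the condition $w_1\in V(S')$. If $I_0=\emptyset$ but $I$ contains a step, then only (1) was used, and we gain the factor by exposing $h_1$ last. Finally, if $I$ contains only items of the link, then $a(I)=O(sK/n)$ by (L). This proves \eqref{eq:b}.

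There are $O((s+1)^{2f+2})$ sets $I$ with $f$ gaps, and $C_0(s+1)^2\theta=o(1)$. Summing \eqref{eq:b} gives $K(\log n)^{O(1)}(\theta+n\theta^2)$, as required.
\end{proof}

Since $K\mu^2(\log n)^{O(1)}\le n^{0.05}$, Lemma~\ref{lem:absorb} follows.
\end{proof}

It remains to combine the lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:absorb} supplies at most $n|V|^5+n=O(n^{8.5})$ random packings. Add to them a single $\gamma$-flexible edge and, if $G$ is tight, a single edge inside $V_0$, each chosen with probability proportional to its mass. By Lemma~\ref{lem:rare} and (T1), both sets of edges have total mass at least $n/2$, so these two packings have overlap at most $30/n$. Let $R$ be the packing given by Lemma~\ref{lem:random}.

We maintain a matching $M$ in the complete graph on $V$. Each of its pairs is either a coloured edge of $G$, or an uncoloured $\lambda$-flexible pair, called a \emph{blank}. The colours in $M$ are always distinct. Initially $M$ consists of the edge items of $R$. An item of $R$ is \emph{intact} if it is a coloured edge of $M$ or a vertex not covered by $M$.

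We shall perform $O(n^{7/8}\tau^{-8})$ operations, each of which affects $O(\tau^{-8})$ items. So all but $n^{0.9}$ items of $R$ are intact at all times. In particular, each of our random packings always has an intact outcome, and there are always at least $n/150$ intact $\gamma$-flexible edges.

First we enlarge $M$. Apply Lemma~\ref{lem:augment}, with $F$ the set of colours of the intact $\gamma$-flexible edges, and switch $M$ along a cheap augmenting path. The new $\lambda$-flexible pairs become blanks. Every other new pair keeps its colour from $F$, and the old edge of that colour, if it is still in $M$, becomes a blank. Alternative (ii) of the lemma is impossible while $|M|\le n$.

If $G$ is loose, we repeat this until $|M|=n$. If $G$ is tight, we continue until $|M|=n+1$ in case (a), and until $|M|=n+2$ in cases (b) and (c). We then delete one or two intact edges inside $V_0$, respectively. The only possible obstacle is that (ii) holds when $|M|=n+1$. In that event $B$ meets $V_0$ by (T1). We switch along a cheap even path so as to uncover a vertex of $V_0$, and delete one intact edge inside $V_0$.

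In every case we now have $|M|=n$, and some spare set $Z$ is uncovered. The number of blanks is $O(n^{7/8}\tau^{-8})$, and it equals the number of missing colours.

Suppose that $xy$ is a blank and $d$ is a missing colour. If $d$ is not good, use an intact exchanger to replace an edge of good colour by an edge of colour $d$. This leaves $Z$ uncovered, as the vertices of $Z$ are saturated. So we may assume that $d$ is good. An intact absorber for $(d,xy,Z)$ from Lemma~\ref{lem:absorb} avoids $\{d,x,y\}\cup Z$. Replace its edge items and the blank $xy$ by the rainbow matching that it provides. Again $|M|=n$ and a spare set is uncovered, and there is one blank fewer. Repeating this, we arrive at a rainbow matching of size $n$.
\end{proof}

\section{Concluding Remarks}

The spare vertices explain the different constants in Theorem~\ref{thm:main}. When $G$ is tight, the only use of a third spare vertex is to rule out $w_{2s}=z_1''$ in Claim~\ref{cl:valid}. In a bipartite graph this equation cannot hold, whereas the example over $\mathbb F_2^k$ shows that it is a real obstruction in general.

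For large $n$ we now know that $2n-1\le\vv^*(n)\le2n+3$, and the cyclic Latin square gives $\vv^*(n)\ge2n+1$ for even $n$. We have not determined the exact value for every $n$. Note that $\vv^*(n)\le2n$ would imply Ryser's conjecture, that Latin squares of odd order have a full transversal, for that order $n$.

We made no attempt to optimise the exponent $1/10000$. However, our proof does not settle Conjectures~\ref{conj:AB} and~\ref{conj:GRWW} for unrestricted multiplicities, where all augmenting paths may have linear length. The following would be a natural next step.

\begin{problem}
Do Conjectures~\ref{conj:AB} and~\ref{conj:GRWW} hold for large $n$ when all edge multiplicities are $o(n)$?
\end{problem}

\appendix
\section{}

We prove Lemma~\ref{lem:random}. We use two known results, in the forms stated in~\cite{EGJ}.
\begin{itemize}
\item \emph{Freedman's inequality}~\cite{Fr}. Suppose that the increments of a martingale have absolute value at most $C$, and that the conditional expectations of their absolute values always sum to at most $\sigma$. Then it deviates by at least $u$ from its initial value with probability at most $2\exp(-u^2/(2C(u+\sigma)))$.
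\item \emph{The Molloy--Reed theorem}~\cite{MR}. For large $\Delta$, the edges of a $3$-uniform hypergraph with degrees at most $\Delta$ and codegrees at most $\Delta^{1/2}$ can be partitioned into at most $\Delta+\Delta^{5/6}\log^5\Delta$ matchings.
\end{itemize}

Mark each item $e$ independently with probability $m(e)/10$. Let $R$ be the set of marked items that meet no other marked item. Then $R$ is a packing, and $q_e=\PP(e\in R)$ lies between $m(e)/15$ and $m(e)/10$. For a packing $T$, put $q(T)=\prod_{e\in T}q_e$. We have $T\subseteq R$ exactly when the items of $T$ are marked and no other item meeting them is. The items meeting more than one member of $T$ have total mass $O(|T|^2\mu/n)$. Hence, for $|T|\le2\log^2n$,
\begin{equation}\label{eq:prod}
q(T)\le\PP(T\subseteq R)\le\big(1+O(|T|^2\mu/n)\big)q(T).
\end{equation}
We show that, with probability $1-o(1)$, the packing $R$ contains the required outcomes and extends to a packing that covers almost all colours.

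For the first assertion we use a device of Bollob\'as~\cite{Bo}. Fix $i$, and let $Y$ be the largest number of pairwise disjoint outcomes of $S_i$ inside $R$. For an outcome $T$, put $y_T=\PP(S_i=T)\mathbf 1_{T\subseteq R}/q(T)$, and let
\[
X=\sum_Ty_T,\qquad Z=\sum_{T\cap T'\ne\emptyset}y_Ty_{T'}.
\]
By \eqref{eq:prod}, we have $\EE X\ge1$ and $\EE Z\le2\ov(S_i)\le2/t_i$. Given $R$, assign independent exponential clocks of rates $y_T$ to the outcomes $T\subseteq R$. Keep each outcome whose clock rings before those of all other outcomes meeting it. Taking the expected number kept and applying the Cauchy--Schwarz inequality, we get
\[
Y\ge\sum_{T\subseteq R}\frac{y_T}{\sum_{T':\,T'\cap T\ne\emptyset}y_{T'}}\qquad\text{and hence}\qquad YZ\ge X^2.
\]
Another application of that inequality gives $\EE Y\ge(\EE X)^2/\EE Z\ge t_i/2$. Marking one more item either adds it to $R$ or removes at most three items from $R$, so it changes $Y$ by at most $3$. The total mass of all items is at most $|V|+n=O(n^{3/2})$. Freedman's inequality for the exposure martingale, with $C=3$ and $\sigma=O(n^{3/2})$, now gives $\PP(Y<t_i/4)\le\exp(-\Omega(n^{0.4}))$. A union bound over $i$ proves the first assertion.

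For the second, let $r_w=\sum_{e\ni w}q_e\le1/10$ be the probability that $R$ covers the point $w$. Let $W$ be a set of at most five points. The items containing two of them have total mass $O(\mu/n)$. In the expansion of $\prod_{w\in W}r_w$, the tuples of items that are not pairwise disjoint also contribute $O(\mu/n)$. So by \eqref{eq:prod}, all points of $W$ are covered with probability $\prod_{w\in W}r_w+O(\mu/n)$. By inclusion--exclusion,
\begin{equation}\label{eq:free}
\PP(R\text{ covers no point of }W)=\big(1+O(\mu/n)\big)\prod_{w\in W}(1-r_w).
\end{equation}

Let $\Delta=n/2$. Form a $3$-uniform hypergraph $\mathcal H$ by keeping each edge item $e$ that meets no item of $R$, independently, with probability
\[
\frac{\Delta\,(m(e)-q_e)}{\prod_{w\in e}(1-r_w)}<1.
\]
Let $d_w$ be the degree of $w$ in $\mathcal H$, let $\xi_w$ indicate that $R$ does not cover $w$, and put
\[
\Delta_w=\frac{\Delta}{1-r_w}\sum_{\text{edge items }e\ni w}(m(e)-q_e).
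\]
The sum of $m(e)-q_e\ge0$ over all items containing $w$ is at most $1-r_w$. So $\Delta_w\le\Delta$, with equality if $w$ is a colour. There are $O(n)$ edge items containing $w$, and all but $O(\mu n)$ pairs of them meet only in $w$. Therefore \eqref{eq:free} gives
\[
\EE d_w=(1-r_w)\Delta_w+O(\mu),\qquad \EE d_w^2=(1-r_w)\Delta_w^2+O(\mu n).
\]
As $d_w\xi_w=d_w$, it follows that $\EE(d_w-\xi_w\Delta_w)^2=O(\mu n)$. Thus $\EE\max\{d_w-\Delta,0\}=O(\sqrt{\mu n})$.

Only $O(n)$ points lie in more than $\Delta$ edge items. So we can make all degrees of $\mathcal H$ at most $\Delta$ by deleting $O(n\sqrt{\mu n})$ edges in expectation. The codegrees are at most $\max\{\mu,2\}$. Let $u=\sum_c(1-r_c)$ be the expected number of colours not covered by $R$. The expected number of remaining edges is $u\Delta-O(n\sqrt{\mu n})$. By the Molloy--Reed theorem, a largest matching in $\mathcal H$ has expected size at least $u-O(n^{6/7})$. Its union with $R$ is a packing that misses $O(n^{6/7})$ colours in expectation. By Markov's inequality, it misses at most $n^{7/8}$ colours with probability $1-o(1)$. This completes the proof of Lemma~\ref{lem:random}. \qed

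\end{document}
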